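\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\cl}{\operatorname{Cl}}
\newcommand{\sink}{\operatorname{Sink}}
\newcommand{\di}{\operatorname{div}}
\newcommand{\m}{\operatorname{Leb}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}

\title{Density of the basins of attractors for three-dimensional flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37C70; Secondary: 37C20, 37D30}
\keywords{Singular-hyperbolic attractor, Quasi-attractor, Sink, Three-dimensional flow.}

\begin{document}
\maketitle

\section{Introduction}

\noindent
Araujo's theorem \cite{A} is a dichotomy for $C^1$ generic surface diffeomorphisms: unless there are infinitely many sinks, almost every orbit tends to one of finitely many hyperbolic attractors. It was extended to nonsingular three-dimensional flows in \cite{AMS}. Morales \cite{M} and Arbieto, Rojas and Santiago \cite{ARS} extended it to all three-dimensional flows by admitting singular-hyperbolic attractors. These results do not say where orbits go when there are infinitely many sinks, a case that nobody has been able to exclude. A priori a whole open set could then miss the basins of all attractors, as happens for diffeomorphisms in dimension three \cite{BLY}.

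In this paper we show that this does not happen. For every $C^1$ generic three-dimensional flow, whatever the number of sinks, the basins of the hyperbolic and singular-hyperbolic attractors form an open and dense set. We also prove that every nontrivial chain class with a singularity is a singular-hyperbolic attractor or repeller. We now give the precise statements.

A \emph{three-dimensional flow} is a $C^1$ vector field $X$ on a closed connected Riemannian three-manifold $M$, and $X_t$ denotes its flow. A property is \emph{$C^1$ generic} if it holds on a residual set of flows. A \emph{critical orbit} is a singularity or a periodic orbit. A \emph{sink} is a hyperbolic attracting critical orbit, and $\sink(X)$ is the union of the sinks. A \emph{saddle} is a hyperbolic periodic orbit that is neither attracting nor repelling. The \emph{index} of a hyperbolic singularity is the dimension of its stable manifold.

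The \emph{basin} of $\Lambda$ is $W^s(\Lambda)=\{x:\omega(x)\subset\Lambda\}$. An \emph{attractor} is a compact transitive set equal to $\bigcap_{t\ge0}X_t(U)$ for some neighborhood $U$ of it. It is \emph{singular-hyperbolic} if its singularities are hyperbolic and it has a dominated splitting $E\oplus F$ in which $E$ is contracted and volume is expanded along $F$. Sinks count as hyperbolic attractors. We write $\cB(X)$ for the union of the basins of all hyperbolic or singular-hyperbolic attractors.

A point $y$ is \emph{chain attainable} from $x$ if pseudo-orbits with arbitrarily small jumps lead from $x$ to $y$. Mutual attainability defines the \emph{chain classes}. A class is \emph{nontrivial} if it is not a critical orbit. A \emph{trapping region} is an open set with smooth boundary along which $X$ points inwards. A \emph{quasi-attractor} is a chain class with a basis of trapping neighborhoods.

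\begin{thA}
The following hold for a $C^1$ generic three-dimensional flow $X$.
\begin{enumerate}
\item $\cB(X)$ is open and dense in $M$.
\item For Lebesgue almost every $x\notin\cB(X)$, the set $\omega(x)$ lies in a chain class that has no singularities and is accumulated by infinitely many sinks.
\item If $X$ has finitely many sinks, then it has finitely many hyperbolic or singular-hyperbolic attractors and $\cB(X)$ has full Lebesgue measure.
\end{enumerate}
\end{thA}

Item (3) is the theorem of \cite{M,ARS}. We do not prove that $\cB(X)$ has full measure when there are infinitely many sinks. That remains open, and item (2) is our partial result on it.

\begin{corollary}\label{surf}
For a $C^1$ generic diffeomorphism of a closed surface, the basins of the hyperbolic attractors form an open and dense set.
\end{corollary}

The main step towards Theorem A is the following.

\begin{thB}
For a $C^1$ generic three-dimensional flow, every quasi-attractor containing a critical orbit is a hyperbolic or singular-hyperbolic attractor.
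\end{thB}

For surface diffeomorphisms, Potrie \cite{Po} proved this under the assumption that the class contains a dissipative periodic orbit. For flows it was known away from homoclinic tangencies, and more generally for dominated classes \cite{GY,CY}.

\begin{corollary}\label{sing}
For a $C^1$ generic three-dimensional flow $X$, every nontrivial chain class with a singularity is a singular-hyperbolic attractor for $X$ or for $-X$.
\end{corollary}

Crovisier and Yang \cite[\S1.1]{CY} conjecture that singular-hyperbolic flows are $C^1$ dense in dimension three. Corollary \ref{sing} settles the part of that conjecture which concerns classes with singularities. By \cite{MPP}, it also shows that generically no nontrivial class contains a singularity with non-real eigenvalues, a problem raised in \cite{CY}.

It is classical that a sink can be created near a dissipative measure without domination \cite{Ma}. Its basin may be very small, however, and we need it to capture a prescribed orbit. This is what the next result provides.

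\begin{thC}
Let $Y$ be a $C^\infty$ three-dimensional flow. Let $\nu$ be an ergodic measure that has no positive Lyapunov exponent and is not supported on a critical orbit. Let $\cU$ be a $C^1$ neighborhood of $Y$ and $\Delta$ an open set with $\nu(\Delta)>0$.

Then there are an open set $W$ meeting $\supp\nu$ and a $C^1$ neighborhood $\mathcal V$ of $Y$ with the following property. Suppose that $Y'\in\mathcal V$, that the backward $Y'$-orbit of $z$ avoids $\Delta$, and that its forward $Y'$-orbit meets $W$. Then some $Z\in\cU$, equal to $Y'$ outside $\Delta$, has a sink whose basin contains $z$.
\end{thC}

We apply Theorem C to smooth approximations of a generic flow. Measures of such approximations were used in \cite{GYZ} to study quasi-attractors away from tangencies.

\section{Proof of Theorem C}

\noindent
All perturbations in this section take place in one flow box, so we first pass to a return map.

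Fix a smooth flow box $\Sigma'\times[0,1]\subset\Delta$ in which $Y$ is constant and vertical. Here $\Sigma'=\Sigma'\times\{0\}$ is a planar disc centered at a point of $\supp\nu$. Let $\Sigma$ be a smaller concentric open disc, $F$ its first return map and $\mu$ the induced probability. Then $\mu$ is ergodic and nonatomic, and the return time is integrable.

For almost every choice of the radius of $\Sigma$, the function $\log\operatorname{dist}(\cdot,\partial\Sigma)$ is integrable for the measure induced on $\Sigma'$. Gronwall's inequality then gives $\chi\in L^1(\mu)$ such that $F$ is smooth on the disc $B(x,e^{-\chi(x)})$, with $DF$, $(DF)^{-1}$ and $D^2F$ bounded there by $e^{\chi(x)}$. The exponents of $F$ are $0$ and some $\lambda\le0$, since two negative exponents would force $\mu$ to be periodic.

Let $F'$ be the return map of a flow $Y'$ close to $Y$. A perturbation of $Y'$ inside the box replaces $F'$ by $F'\circ h$. There is $\eps\in(0,1)$ such that any finite number of the following operations, performed on disjoint discs, gives a flow in $\cU$. Here and later $\psi$ is a bump function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

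\emph{Push.} The map $h$ is supported in $B(a,\varrho)$ and sends $a$ to a prescribed $b$ with $|b-a|\le\eps\varrho$. This is the lift property of \cite{PR}: one interpolates across the box between the orbits of $a$ and $b$, and makes the interpolating curve an orbit.

\emph{Contraction.} We add $-2\eps\beta(s)\psi(|x-a|/\varrho)(x-a)$ to the slope of the flow, where $\beta$ is a bump function of the height $s$ with integral $1$. For $Y'=Y$, the map $h$ is supported in $B(a,2\varrho)$ and is the homothety of ratio $e^{-2\eps}$ on $B(a,\varrho)$. Once the discs are fixed and $Y'$ is close enough to $Y$, it is $C^1$ close to this map and supported in $B(a,3\varrho)$.

We begin with a form of Pugh's algebraic lemma \cite{PR}.

\begin{lemma}\label{pugh}
Let $A_l$ be $3r$ invertible $2\times2$ matrices. There are a Euclidean norm $[\cdot]$ and operators $M_l$, symmetric and nonnegative for this norm, such that
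$$\sum M_l=I,\qquad |A_lM_lv|\le\iota_l[v]/r,\qquad\text{where }\iota_l=\min_{[v]=1}|A_lv|.$$
The eccentricity of $[\cdot]$ is bounded in terms of $\max\|A_l^{\pm1}\|$.
\end{lemma}

\begin{proof}
Put $S_l=(A_l^TA_l)^{-1}$. The symmetric matrices of trace one form a plane. By Tverberg's theorem \cite{T}, the indices split into $r$ groups, and there are $t_l\ge0$, such that $\sum t_lS_l$ is the same positive matrix $S$ for each group. Set $[v]^2=v^TS^{-1}v$ and $M_l=t_lS_lS^{-1}/r$.

After a linear change of the variable $v$ we have $S=I$. Then $t_lS_l\le I$, so $t_l\le\iota_l^2$ and
$$|A_lM_lv|^2=t_l^2\,v^TS_lv/r^2\le t_l[v]^2/r^2.\qedhere$$
\end{proof}

A partial sum $M'$ of the $M_l$ satisfies $0\le M'\le I$. Hence $p+M'(q-p)$ lies in the $[\cdot]$-ball with diameter $pq$.

The next lemma moves an orbit closer to a given one. Its proof is the shortcut procedure of Hayashi \cite{H} and Bonatti and Crovisier \cite{BC}.

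\begin{lemma}\label{hay}
For every $\kappa>1$ there is $m=3r$ with the following property. Let $f$ be an injective map defined on a subset of the plane. Let $D$ be a disc centered at $o$ such that $D,fD,\dots,f^mD$ are defined and disjoint, and
\begin{equation}\label{lin}
\tfrac12|A_l(a-b)|\le|f^la-f^lb|\le2|A_l(a-b)|\qquad(a,b\in D,\ 0\le l\le m)
\end{equation}
for some invertible matrices $A_l$. Let $[\cdot]$ be given by Lemma \ref{pugh} for $A_0,\dots,A_{m-1}$. Let $z_0,\dots,z_N$ be an orbit such that $z_0$ has no preimage and $v=z_{N-m}\ne o$. Put $R=[v-o]$ and suppose that
$$\Omega=\{x:R/(4\kappa)<[x-o]<2R\}\subset D.$$
Then there is a product $h$ of pushes, on disjoint discs in $\hat\Omega=\bigcup_{l<m}f^l\Omega$, such that the $f\circ h$-orbit of $z_0$ reaches $f^m(o+(v-o)/\kappa)$ and until then stays in $\{z_0,\dots,z_{N-1}\}\cup\hat\Omega$.
\end{lemma}

\begin{proof}
Let $d(x)$ be the $[\cdot]$-distance to $\partial\Omega$. Divide $\Omega$ into Whitney squares with diameters between $d/100$ and $d/10$. Every visit of the orbit to $\hat\Omega$ is part of a passage that starts in $\Omega$.

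Among the points preceding $v$, let $p$ be the first one in $\Omega$ and $q$ the last one in the square of $p$. Delete what lies between them and repeat from $f^mq$. This gives pairs $(p,q)$ in distinct squares. Add the final pair $(v,o+(v-o)/\kappa)$.

For each pair put $a_l=p+(M_0+\dots+M_{l-1})(q-p)$. The points $f^la_l$ form a pseudo-orbit from $p$ to $f^mq$, which at level $l$ jumps from $f^la_l$ to $f^la_{l+1}$. Since $a_l$ lies in the ball with diameter $pq$, we have $[q-p]\le2\kappa d(a_l)$. So the jump is at most $4\kappa\iota_ld(a_l)/r$. Moreover, at each level a ball $\{[x-a]\le d(a)/2\}$ contains at most $n_0$ of the points $a_l$, where $n_0$ is an absolute constant.

Attach to each point $f^la$ the disc of radius $\tau\iota_ld(a)$, where $\tau=4\kappa/(\eps r)$. Its jump is then a push in that disc. Suppose that two discs, of radii $\varrho$ and $\varrho'$, meet. Let the earlier point jump directly to the target of the later one, delete the intervening part of the pseudo-orbit, and give the earlier point the radius $2(\varrho+\varrho')/\eps$. The new jump is again a push. We say that the earlier point now accounts for all the points that either of them accounted for.

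Take $r$ so large that $(10/\eps)^{2n_0}\tau<1/10$. By induction, if $f^la$ accounts for $k$ points, then its radius is at most $(10/\eps)^k\tau\iota_ld(a)$, and the $f^l$-preimages of those points lie within $[\cdot]$-distance $(10/\eps)^k\tau d(a)$ of $a$. Hence $k\le n_0$ at every stage, and the discs remain in $f^l\Omega$. Each step shortens the pseudo-orbit, so the process ends with disjoint discs.
\end{proof}

To close an orbit we need a return that is separated from the earlier ones. The next lemma plays the role of the selection step in Ma\~n\'e's ergodic closing lemma \cite{Ma}. We write $y_k=F^ky$.

\begin{lemma}\label{count}
There is an absolute constant $\theta>0$ with the following property. Let $[\cdot]_y$ be a measurable family of Euclidean norms. If $t$ is large, then for $y$ outside a set of measure $1/8$ there is $1\le n\le t$ such that $R=[y_n-y]_y$ satisfies
$$R\le3\min_{1\le j\le t}[y_j-y]_y,\qquad [y_j-y]_y\ge(1+\theta)R\quad(1\le j<n).$$
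\end{lemma}

\begin{proof}
Suppose first that the norm is constant. Let $\vartheta=2^{-p}$ and $d_i=\min_{1\le j\le t}[y_{i+j}-y_i]$. Call $i$ \emph{crowded} if each of the annuli
$$(1+a\vartheta)d_i\le[x-y_i]<(1+(a+1)\vartheta)d_i,\qquad a=0,\dots,2^p-1,$$
contains one of $y_{i+1},\dots,y_{i+t}$. If $0$ is not crowded, take an empty annulus and the first iterate $y_n$ in the disc that it surrounds. This gives the conclusion with $R\le2d_0$ and $\theta=\vartheta/2$.

Let $n_k$ be the number of dyadic squares of side $2^{-k}$ that meet $\{y_0,\dots,y_{2t}\}$. Let $c_k$ be the number of crowded $i\le t$ with $2\le2^kd_i<4$. The corresponding points $y_i$ lie in different squares, because $[y_i-y_{i'}]\ge d_i$ for $i<i'\le t$. For each of them, one of the $17^2$ nearest squares contains at least $c/\vartheta$ occupied squares of side $2^{-k-p}$, with $c$ absolute.

For large $p$ it follows that $n_{k+p}-n_k\ge c'c_k/\vartheta$, with $c'$ absolute. Since $n_k\le2t+1$, summing gives $\sum c_k\le\vartheta p(2t+1)/c'$. Integrating over $y$, the probability that $0$ is crowded is at most $2\vartheta p/c'$. Fix $p$ so that this is less than $1/16$.

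In general, take finitely many disjoint compact sets of total measure close to $1$, on each of which the norm is within a factor $1+\vartheta/10$ of a constant one. Apply the count separately in disjoint neighborhoods of these sets, using only the orbit points in each neighborhood. This is legitimate because $d_0\to0$ almost everywhere as $t\to\infty$. We get the lemma with $\theta=\vartheta/10$.
\end{proof}

We now fix some constants. Let $\gamma=\eps/4$ if $\lambda=0$ and $\gamma=\min(\eps,|\lambda|)/4$ otherwise. Let $\delta=\gamma/20$. The Lyapunov norm
$$\|v\|_x=\sum_{n\ge0}e^{-\delta n}|DF^n(x)v|$$
satisfies $|v|\le\|v\|_x\le K(x)|v|$, where $\log K\circ F-\log K$ is integrable. By the usual tempering argument there is a measurable $\ell$ with $0<\ell\le1/K$ and $e^{-\delta}\le\ell\circ F/\ell\le e^\delta$, such that $F$ is defined on $B(x,\ell(x))$ and is $e^{2\delta}$-Lipschitz there from $\|\cdot\|_x$ to $\|\cdot\|_{Fx}$.

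Choose $K_0$ with $\mu(K\le K_0)>3/4$. Put $\kappa=20K_0$ and take $m$ from Lemma \ref{hay}. Finally, fix a compact set $G$ with $\mu(G)>1/2$ on which $K\le K_0$ and the functions $\chi\circ F^{-j}$, $0\le j\le m$, are bounded.

The key lemma gives a periodic pseudo-orbit whose jumps are much smaller than the distances between its points.

\begin{lemma}\label{tube}
For every $\eta>0$ there are a cyclic sequence $(x_k)_{k\in\mathbb Z/n}$ in $\Sigma$, radii $\rho_k\in(0,\eta)$, norms $\|\cdot\|_k\ge|\cdot|/\rho_k$ and a set of \emph{active} indices with the following properties.
\begin{itemize}
\item[(T1)] On $\{\|x-x_k\|_k\le1\}$ the map $F$ is smooth and is Lipschitz from $\|\cdot\|_k$ to $\|\cdot\|_{k+1}$, with constant $e^{\eps-\delta}$ if $k$ is active and $e^{-\delta}$ otherwise. Also $\|Fx_k-x_{k+1}\|_{k+1}\le\eta$.
\item[(T2)] $|x_k-x_j|\ge(\rho_k+\rho_j)/\eta$ for $j\ne k$.
\item[(T3)] If $k$ is active, then $\|\cdot\|_k\le K_0|\cdot|/\rho_k$, and there is $g\in G$ such that $|x_{k-j}-F^{-j}g|\le\eta$ and $|\log(\rho_{k-j}/\rho_k)|\le\eps m$ for $0\le j\le m$.
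\item[(T4)] More than $1/\eta$ indices are active, and some active $x_k$ lies in $\supp\mu$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step 1: a regular set.} The function $\phi=\exp(3\delta+\gamma-\eps1_G)$ satisfies $\int\log\phi\,d\mu<0$. So $w(x)=\inf_{a\ge0}\prod_{j<a}\phi(F^jx)^{-1}$ is positive almost everywhere. Since $w=\min(1,w\circ F/\phi)$, we have
\begin{equation}\label{w}
w\le1,\qquad \phi\le w\circ F/w\le e^{3\delta+\gamma}.
\end{equation}
Choose $C_1$ and a set $P$ with $\mu(P)>3/4$ on which $w,\ell\ge1/C_1$. We also require that along the orbit of any point of $P$, at time $k\in\mathbb Z$, the growth of vectors in the Oseledets spaces and the angle between these spaces are controlled up to the factor $C_1e^{\gamma|k|/2}$.

We shall fix a small $\zeta>0$, then a large integer $r$, and then a large $t$. The letter $c$ denotes positive constants independent of these choices and of the point $y$ below.

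\emph{Step 2: moves in the past.} For typical $y\in P$, let $J$ consist of the last $3r$ times $l<0$ with $y_l\in P$. Put $A_k=DF^k(y)$.

If $\lambda=0$, take $[\cdot]$ and $M_l$ from Lemma \ref{pugh} for $(A_l)_{l\in J}$, and put $b_l=\iota_l$. If $\lambda<0$, let $e^0,e^s$ be unit Oseledets vectors for the exponents $0,\lambda$. Let $[\cdot]$ make them orthonormal, and put $M_l=\Pi/(3r)$ and $b_l=|A_le^0|$, where $\Pi$ is the projection on $\mathbb Re^0$ along $e^s$. In both cases write
$$\iota_k=\min_{[v]=1}|A_kv|,\qquad \hat b_k=\max_{l\in J}b_le^{-\gamma|k-l|}.$$
Then
\begin{equation}\label{moves}
|A_lM_lv|\le b_l[v]/r\quad(l\in J),\qquad \iota_k\ge c\,\hat b_k\quad(k\le0).
\end{equation}
The second inequality holds because $y_l\in P$ for $l\in J$. When $\lambda<0$ we also use that $|A_ke^s|\ge c|A_ke^0|$ for $k\le0$.

Put $N=m+1-\min J$. Choose $N'\ge N$ with $y_{N'}\in P$ and $e^{-2\gamma N'}\le\hat b_0/r$. Make all these choices measurably. Take a compact set $P'\subset P$ of typical points, with $\mu(P')>1/2$, on which these data and all the functions $F^k$ and $\chi\circ F^k$ are continuous. Then the estimate \eqref{lin} holds for $F^k$, $-N\le k\le N'$, on a disc of fixed radius about each $y\in P'$.

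\emph{Step 3: choice of the return.} Put
$$u(y)=\min\Big\{\ell(y),\ \min_{1\le j\le t}\|y_j-y\|_y\Big\}.$$
The Lipschitz estimate gives $u\circ F\le e^{2\delta}u$. So $2\delta+\log u-\log u\circ F$ is nonnegative. Its integral is $2\delta$, because a coboundary that is bounded below has integral zero. By the maximal ergodic inequality, outside a set of measure $1/8$ we have $u(y_k)\ge e^{-16\delta k}u(y)$ for all $k\ge0$.

Choose $y\in P'$ with this property that also satisfies Lemma \ref{count}, and let $n$ and $R$ be given by that lemma. As $t\to\infty$ we have $R\to0$ and $n\to\infty$, uniformly on $P'$. Now $u(y)\ge\iota_0R/3$ and $K(y_k)\le C_1e^{\delta k}$. Therefore
\begin{equation}\label{sep}
|y_{k+j}-y_k|\ge c\,\iota_0Re^{-\gamma k}\ge cR\,\hat b_k\qquad(k\ge0,\ 1\le j\le t).
\end{equation}

\emph{Step 4: the sequence.} We index it by $-N\le k<n-N$. Put
$$a_k=y+\Big(I-\sum_{l\in J,\ l\le k}M_l\Big)(y_n-y),\qquad
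x_k=\begin{cases}F^ka_k,&k<N',\\ y_k,&k\ge N'.\end{cases}$$
It is cyclic because $x_{-N}=y_{n-N}$. Note that $[a_k-y]\le R$. For $k\ge0$ we have $a_k=y$ if $\lambda=0$, and $a_k-y\in\mathbb Re^s$ if $\lambda<0$. Hence
\begin{equation}\label{decay}
|F^ka_k-y_k|\le2C_1e^{-3\gamma k}R\qquad(0\le k\le N').
\end{equation}
Let $\rho_k=\zeta R\,\hat b_kw(y_k)$ for $k\ge-N+m$, and $\rho_k=e^{-\eps}\rho_{k+1}$ for the first $m$ indices. Thus $\rho_k\le\zeta R\,\hat b_k$ for every $k$. Put $\|\cdot\|_k=\|\cdot\|_{y_k}/\rho_k$. Call $k$ active if $k\ge-N+m$ and $y_k\in G$.

\emph{Step 5: verification.} We claim that
\begin{equation}\label{sep2}
|x_k-x_j|\ge cR\,\hat b_k\qquad(k<j,\ j\ge N').
\end{equation}
If $x_k=y_k$ and $k\ge0$, this is \eqref{sep}. Let $k<N'$. If $x_j=y_j$ is near $y_k$, it is the image under $F^k$ of the nearby point $y_{j-k}$, and $1\le j-k<n$. So $[y_{j-k}-a_k]\ge\theta R$ by Lemma \ref{count}, and
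$$|x_j-x_k|\ge\theta\iota_kR/2.$$
For $k\le0$ the claim now follows from \eqref{moves}.

There remains the case $0<k<N'$ with $\lambda<0$, in which $\iota_0$ is bounded above and below. For $k$ beyond a constant independent of $r$, we use \eqref{sep} and \eqref{decay}. For the boundedly many other $k$ we have $\iota_k\ge c\ge c^2\hat b_k$, and the last display applies. This proves \eqref{sep2}.

For $k<j$ and $j\ge N'$ we have $\hat b_j\le\hat b_k$. The points $x_k$ with $k<N'$ stay apart from one another as $R\to0$. So (T2) holds if $\zeta\le c\eta/2$ and $t$ is large.

Jumps occur only at the indices in $J$ and at $N'$, where $y_k\in P$. By \eqref{moves}, \eqref{decay} and the choice of $N'$, their size in the norm $\|\cdot\|_k$ is at most $2C_1^3/(\zeta r)$. This is less than $\eta$ for large $r$.

For large $t$ we have $B(x_k,\rho_k)\subset B(y_k,\ell(y_k))$, since $\rho_k\le\zeta R\,\hat b_0e^{-\gamma k}$ for $k\ge0$. The Lipschitz constant at $k$ is therefore $e^{2\delta}\rho_k/\rho_{k+1}$, which is as required by \eqref{w}. The only exception is the last index, where the constant is at most $e^{2\delta}K(y_{-N})\rho_{n-N-1}/\rho_{-N}$. This tends to zero as $n\to\infty$. So (T1) holds.

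Consecutive radii differ by a factor at most $e^\eps$, except at the end of the sequence. This gives (T3) with $g=y_k$. Finally, \eqref{w} shows that at least $(\gamma k-\log C_1)/\eps$ of the points $y_0,\dots,y_{k-1}$ lie in $G$. This gives (T4).
\end{proof}

\begin{proof}[Proof of Theorem C]
Take the sequence of Lemma \ref{tube} with $\eta$ small. Fix any active index, renumber so that it is $0$, and put $\rho=\rho_0$ and $o=x_{-m}$.

By (T3) and the choice of $G$, the derivatives of $F,\dots,F^m$ near $o$ and their inverses are bounded independently of $\eta$, and \eqref{lin} holds on a disc of fixed radius. By (T1), $|F^lo-x_{l-m}|=O(\eta\rho)$ for $l\le m$. Together with (T2), this gives a constant $\Lambda$, independent of $\eta$, such that the following hold for small $\eta$.
\begin{itemize}
\item[(a)] Every point $z'$ with $\rho/K_0\le|z'-x_0|\le3\rho$ is of the form $F^mv$, with $v$ satisfying the geometric hypotheses of Lemma \ref{hay}.
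\item[(b)] The set $F^l\Omega$ of that lemma lies in the annulus $\rho/\Lambda<|x-x_{l-m}|<\Lambda\rho$.
\item[(c)] The endpoint $F^m(o+(v-o)/\kappa)$ lies in $B(x_0,\rho/K_0)$. Indeed, it is within $16\rho/\kappa$ of $F^mo$.
\end{itemize}

Put $s_*=e^{-\eps m}/(3\Lambda)$. For $0\le k<n$ let $s_k=\max(s_*,e^{-\eps i_k})$, where $i_k$ is the number of active indices in $[0,k)$. By (T4), $s_k=s_*$ for the last $m$ indices. Perform a contraction with center $x_k$ and radius $s_k\rho_k$ at every active $k$. By (T2), the discs $B(x_k,3s_k\rho_k)$ are pairwise disjoint. By (T2), (T3) and the choice of $s_*$, they miss the annuli in (b).

Let $T_k=\{\|x-x_k\|_k\le s_k\}$, and assume $\eta<(1-e^{-\delta})s_*$. By (T1), the perturbed return map sends $T_k$ into the interior of $T_{k+1}$ with Lipschitz constant at most $e^{-\delta}$. So there is a sink whose basin contains $T_0\supset B(x_0,\rho/K_0)$.

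There are finitely many active indices. Hence there is a neighborhood $\mathcal V$ of $Y$ on which all these conclusions persist, whichever active index is used as the origin. Let $W$ be a small neighborhood of an active point $x_k\in\supp\mu$, such that orbits through $W$ cross $B(x_k,\rho_k)$.

Let $Y'$ and $z$ be as in the theorem, and let $z_0,z_1,\dots$ be the successive crossings of $\Sigma$ by the orbit of $z$. Then $z_0$ has no $F'$-preimage. Let $z_N$ be the first crossing that lies in $B(x_k,3\rho_k)$ for some active $k$. Use this $k$ as the origin and perform the contractions. They do not affect $z_0,\dots,z_N$.

If $z_N\in B(x_0,\rho/K_0)$, we are done. Otherwise apply Lemma \ref{hay} to $F'$. The pushes miss the sets $T_k$, and the new orbit misses the contractions until it enters $T_0$. Thus $z$ is attracted by the sink.
\end{proof}

\section{Proof of Theorem B}

\noindent
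We first collect the known results that we use. Let $P_t$ be the linear Poincar\'e flow, that is, $DX_t$ followed by orthogonal projection to the normal bundle of $X$. A pair of $P_t$-invariant line fields $N^s,N^u$ is \emph{$T$-dominated} if $\|P_T|N^s\|\le\frac12\|P_T|N^u\|$ everywhere. A set is \emph{LPF-dominated} if its regular part carries such a pair for some $T$. Domination with a fixed $T$ passes to limits at regular points. For a periodic orbit $O$, we write $\di(O)$ for the mean of the divergence over $O$.

A $C^1$ generic flow $X$ has the following properties.
\begin{itemize}
\item[(G1)] It is Kupka--Smale. At each singularity the eigenvalues are simple, and no sum of two or three of their real parts vanishes.
\item[(G2)] The critical orbits are dense in the chain recurrent set. A chain class containing a saddle is its homoclinic class. For a residual set of points $x$, the set $\omega(x)$ is a quasi-attractor \cite{BC,MP}.
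\item[(G3)] If a nontrivial class contains a singularity $\sigma$ of index $2$, then it is a quasi-attractor and each branch of $W^u(\sigma)$ is dense in it. For index $1$ the same holds with $-X$ (\cite{GY}; see also \cite[Lemma 2.6]{M}).
\item[(G4)] A nonsingular LPF-dominated compact invariant set is hyperbolic \cite[Lemma 2.1]{M}. A nontrivial LPF-dominated class with a singularity is a singular-hyperbolic attractor for $X$ or $-X$ (\cite[Theorem A]{CY} and \cite[Theorem C]{GY}).
\item[(G5)] Singular-hyperbolic attractors with singularities, for $X$ or $-X$, have measure zero. So do the basins of the hyperbolic classes that are not attractors (\cite{AMS} and \cite[Lemmas 3.2, 3.3]{M}).
\item[(G6)] Let $S(Y)$ denote either $W^u(q_Y)$, for the continuation of a critical orbit $q$ of $X$, or a fixed ball $U$ from a countable basis of $M$. If $S(X)$ meets no basin of a sink, then the same is true of $S(Y)$ for all $Y$ near $X$.
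\end{itemize}
Property (G6) holds because meeting the basin of a sink is an open condition, and the boundary of an open set is nowhere dense. We also use three tools.

\emph{Connecting lemma for pseudo-orbits} (\cite{BC}; for flows see \cite[\S3.2]{GY}). Let $Y$ be Kupka--Smale and let $y$ be chain attainable from $z\in S(Y)$. There are flows $Y'$ arbitrarily close to $Y$ with a forward orbit that starts in $S(Y')$ and passes arbitrarily close to $y$. When $S=U$ the orbit starts at $z$. If $y$ is periodic, the orbit can be made to converge to the continuation of the orbit of $y$.

\emph{Katok's theorem} (\cite{K}; for flows with singularities see \cite{LLL} and \cite[Theorem A]{LL}). Let $Y$ be smooth. Let $\nu$ be an ergodic measure, not supported on a singularity, with a positive and a negative exponent. Then the chain class of $\supp\nu$ contains saddles $O$ with $\di(O)$ arbitrarily close to $\int\di Y\,d\nu$.

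\emph{Linear perturbations} (\cite{Ma,BGV}; \cite[Proposition 3.1]{BV}). Fix $C,\eps>0$. For all large $T$, a planar equation $\dot v=A(t)v$ with $\|A\|\le C$ has the following properties.
\begin{itemize}
\item[(L1)] If two solutions satisfy $|u(0)|=|s(0)|=1$ and $|s(T)|\ge|u(T)|/2$, then an $\eps$-perturbation of $A$ on $[0,T]$ carries the line of $u(0)$ to the line of $s(T)$.
\item[(L2)] If the equation is periodic of period at least $T$, and is a saddle that is not $T$-dominated, then a trace-free $\eps$-perturbation gives its multipliers equal modulus.
\end{itemize}

Finally, we use some routine $C^1$-small modifications. We may smooth a flow, linearize it near a singularity, or make a transition map affine near a point. If such a modification breaks a given connection between critical orbits, a small push restores it.

The next lemma is a flow version of the argument of Gourmelon \cite{Go} and Potrie \cite{Po}.

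\begin{lemma}\label{per}
For every neighborhood $\cU$ of a flow $X$ there is $T$ with the following property. Let $Y$ be smooth and close to $X$. Let $O$ be a saddle of $Y$ of period $\pi\ge T$, with $\di(O)\le1/T$, that is not $T$-dominated. Let $z\in W^s(O)$. Then $O$ is a sink attracting $z$ for some $Z\in\cU$ that equals $Y$ outside an arbitrarily small neighborhood of $O$.
\end{lemma}

\begin{proof}
Use tubular coordinates $(t,x)$, isometric in $x$ along $O$, in which $W^s_{\rm loc}(O)$ is linear in each fiber. Orbits are graphs of solutions of
$$\dot x=V(t,x)=A(t)x+O(|x|^2),$$
where $\|A\|$ is bounded in terms of $X$. Suppose we add to $V$ a term $e$ supported in $|x|\le\varrho$, with $\|\partial_xe\|\le\eps$ and $e,\partial_te=O(|x|)$. This changes the flow by $O(\eps)+o(1)$ in the $C^1$ topology as $\varrho\to0$, and the constant in $O(\eps)$ does not depend on $O$. Fix a small $\eps$ and then a large $T$.

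First add $-\eps\psi(|x|/\varrho)x$. This field is tangent to $W^s_{\rm loc}(O)$ and points towards $O$, so $z$ still converges to $O$. If $O$ has become a sink, we are done. In any case the product of its multipliers now has modulus at most $e^{-\eps\pi}<1/100$.

Take $E(t)$ from (L2). Let $s_1$ be the first $s$ for which $A-\eps I+sE$ has spectral radius $1/2$ over the period. For $0\le s\le s_1$ the smaller multiplier is real and simple, with modulus at most $1/50$. Let $L_s(t)$ be its invariant line field.

Let $s(t)$ increase very slowly from $0$ to $s_1$. Let $v(t)\in L_{s(t)}(t)$ be a vector whose length changes at the instantaneous rate of the equation $A-\eps I+s(t)E$ on this line. Then
$$|\dot v-Av|\le3\eps|v|,\qquad |v(t+\pi)|\le|v(t)|/10.$$

Now add $s_1\psi(|x|/\varrho_1)E(t)x$, with $\varrho_1\ll\varrho$. This makes $O$ a sink. Consider a curve $c(t)$ that follows the orbit of $z$ down to a scale between $\varrho_1$ and $\varrho$. It then follows a multiple of $v(t)$ down to a scale much smaller than $\varrho_1$, and finally an orbit in the strong stable manifold of the sink. These two orbits are tangent to $L_0$ and $L_{s_1}$. So we can interpolate over one turn at each junction and obtain, for the current $V$,
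$$|\dot c-V(t,c)|\le C\eps|c|,\qquad |c(t+\pi)|\le|c(t)|/4$$
at these scales, with $C$ absolute. Add
$$\psi\big(4|x-c(t)|/|c(t)|\big)\,\big(\dot c-V(t,c)\big).$$
Its supports along different turns are disjoint and avoid $O$. It has size $O(\eps)$ and makes $c$ an orbit.
\end{proof}

Next we treat dissipative singularities. The saddles in the proof are those of Shilnikov's homoclinic bifurcations \cite{Sh}.

\begin{lemma}\label{loop}
Let $X$ be $C^1$ generic and let $A$ be a nontrivial quasi-attractor that is not LPF-dominated. Let $\sigma\in A$ be a singularity with $\di X(\sigma)<0$. Then there are smooth flows $Y$ arbitrarily close to $X$ for which $W^u(\sigma_Y)$ meets the stable manifold of a sink or a saddle $O$ with $\di(O)<0$.
\end{lemma}

\begin{proof}
By (G3) and Hayashi's connecting lemma \cite{H}, an arbitrarily small perturbation creates a homoclinic loop of $\sigma$. We may assume that the flow is smooth and is linear near $\sigma$. If $\sigma$ has index $1$, reverse time.

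Let $\lambda>0$ be the unstable eigenvalue, and let $-\alpha\lambda\ge-\beta\lambda$ be the real parts of the other two. Then $\alpha\ne1$. We have $\alpha+\beta>1$ if the original index is $2$, and $\alpha+\beta<1$ if it is $1$. When the eigenvalues are real, we arrange that the loop returns along the weak eigenline.

Take an entrance section with coordinates $(x,y)$, where $\{x=0\}\subset W^s(\sigma)$ and the loop arrives at the origin. For $x>0$, the passage to an exit section is
$$L(x,y)=(x^\alpha,x^\beta y)\quad\text{or}\quad L(x,y)=(1+y)x^\alpha\big(\cos(\omega\log x),\sin(\omega\log x)\big).$$
We make the transition back to the entrance affine and then translate it. It becomes $w\mapsto(t+\ell_1(w),\ell_2(w))$, where $\ell_1,\ell_2$ are linear and $t$ is a small parameter. A branch of $W^u(\sigma)$ arrives at $(t,0)$. Let $\Phi$ be the return map. The periodic orbits found below spend almost all their time near $\sigma$, so they have negative divergence for the original direction of time.

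\emph{Case 1: $\alpha>1$.} The index is $2$. For small $t>0$, the map $\Phi$ contracts $[t/2,2t]\times[-t,t]$ into itself. The resulting sink attracts $(t,0)$.

\emph{Case 2: $\alpha<1$, with non-real eigenvalues.} Choose a small $x_*$ with $\ell_1(L(x_*,0))=0$. Put $t=x_*$ and $x=x_*(1+\xi)$. For a constant $a\neq0$, the map $\Phi$ becomes
$$\xi'=\pm a\,x_*^{\alpha-1}(1+y)(1+\xi)^\alpha\sin(\omega\log(1+\xi)),\qquad y'=O(x_*^\alpha),$$
where the error term is in the $C^1$ sense. On a fixed small square this is a horseshoe map with one strip, whose expansion tends to infinity as $x_*\to0$. So it has a saddle fixed point whose unstable manifold crosses $\xi=-1$, that is, meets $W^s(\sigma)$. This proves the lemma for index $1$. Moreover, $\Phi$ contracts the line $\xi=0$ into itself, so $(t,0)$ lies in the stable manifold of the saddle. This proves it for index $2$.

\emph{Case 3: $\alpha<1$, with real eigenvalues and index $1$.} We may assume $a=\ell_1(1,0)\ne0$. With $t=x_*-ax_*^\alpha$ and $\xi$ as before,
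$$\xi'=x_*^{\alpha-1}\big(a(1+\xi)^\alpha-a+O(x_*^{\beta-\alpha})\big),\qquad y'=O(x_*^\alpha).$$
We conclude as in Case 2.

\emph{Case 4: $\alpha<1$, with real eigenvalues and index $2$.} Along the part of the loop between the sections, let $N^u$ be the line field generated by $(1,0)$ at the exit. Let $N^s$ be the one generated by $\partial_y$ at the entrance. As the flows converge to $X$, these parts of the loops accumulate on a whole unstable branch of $\sigma$, which is dense in $A$.

Since $A$ is not LPF-dominated, the pairs $N^s,N^u$ cannot all be $T$-dominated for a fixed $T$. By (L1), an arbitrarily small perturbation along a suitable loop gives $\ell_1(1,0)=0$. We do this before making the transition affine.

Take $1-\beta<\alpha'<\alpha$, and put $x=t\xi$ and $y=t^{\alpha'}\upsilon$. For constants $a_i$, the map $\Phi$ becomes
$$\xi'=1+a_1t^{\alpha'+\beta-1}\xi^\beta\upsilon,\qquad \upsilon'=a_2t^{\alpha-\alpha'}\xi^\alpha+a_3t^\beta\xi^\beta\upsilon.$$
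As $t\to0$ it converges in the $C^1$ topology on $[1/2,2]\times[-1,1]$ to the constant $(1,0)$. So a sink attracts the unstable branch.
\end{proof}

\begin{lemma}\label{lim}
Let $X$ be $C^1$ generic and let $C$ be a chain class that is not LPF-dominated. Let $O_k$ be saddles of flows $Y_k\to X$ that converge to a subset of $C$, with $\limsup\di(O_k)\le0$. Suppose that they have bounded periods or are $T_0$-dominated for a fixed $T_0$.

Then $C$ contains a saddle $p$ and, for every $T$, a saddle $O$ homoclinically related to $p$ that has period greater than $T$, satisfies $\di(O)<1/T$, and is not $T$-dominated.
\end{lemma}

\begin{proof}
The Hausdorff limit $\Gamma$ is chain transitive and LPF-dominated. If the periods are bounded, it is a saddle. If $\Gamma$ contained a singularity, it would contain regular points of both its invariant manifolds. Then $\Gamma=C$ by (G3), contrary to the hypothesis. So $\Gamma$ is hyperbolic by (G4).

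For large $k$, the orbit $O_k$ therefore continues to a saddle $p_k$ of $X$ near $\Gamma$. These saddles lie in $C$, are homoclinically related, and satisfy $\limsup\di(p_k)\le0$. By (G2), $C$ is their homoclinic class. So there are saddles related to $p_k$ that are $1/k$-dense in $C$, have period greater than $k$, and have divergence within $1/k$ of $\di(p_k)$. For a fixed $T$, only finitely many of these can be $T$-dominated.
\end{proof}

\begin{proposition}\label{main}
Let $X$ be $C^1$ generic and let $A$ be a quasi-attractor other than a sink. Suppose that one of the following holds.
\begin{enumerate}
\item $A$ contains a critical orbit.
\item Some ball $U$ of the basis meets $W^s(A)$, is not contained in $A$, and meets no basin of a sink.
\end{enumerate}
Then $A$ is LPF-dominated.
\end{proposition}

\begin{proof}
Suppose not. If $A$ contains a critical orbit $q$, put $S(Y)=W^u(q_Y)$, taking for $q$ a singularity of negative divergence whenever $A$ has one. Then $S(X)\subset A$ meets no basin of a sink. Otherwise put $S(Y)=U$. By (G6) there is a neighborhood $\cU$ of $X$ such that
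\begin{equation}\label{nosink}
S(Y)\text{ meets no basin of a sink, for every }Y\in\cU.
\end{equation}

We claim that, for every small trapping neighborhood $V$ of $A$ and every $\delta>0$, there are smooth flows $Y$ arbitrarily close to $X$ with a saddle $O\subset V$ such that $\di(O)<\delta$ and $W^s(O)\cap S(Y)\ne\emptyset$.

If $A$ has a singularity of negative divergence, the claim follows from Lemma \ref{loop} and \eqref{nosink}. Otherwise take a smooth Kupka--Smale flow $Y$ close to $X$. All its singularities in $V$ have positive divergence. Choose $z\in S(Y)$ whose forward orbit enters $V$. When $S=U$ we can take $z\notin\cl(V)$: either $U$ meets $W^s(A)\setminus A$, or $U$ crosses $\partial V$. By Conley theory, some quasi-attractor $Q\subset V$ of $Y$ is chain attainable from $z$.

Every trapping neighborhood $V'$ of $Q$ satisfies $\m(Y_tV')\le\m(V')$ for $t>0$. By Liouville's formula and Jensen's inequality, the time averages of normalized volume on $V'$ give $\di Y$ a nonpositive integral. Letting $t\to\infty$ and shrinking $V'$, we find an ergodic measure $\nu$ on $Q$ with $\int\di Y\,d\nu\le0$. It is not supported on a singularity. There are three cases.

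If $\nu$ is periodic, the connecting lemma and \eqref{nosink} show that its orbit is a saddle and give the claim.

If $\nu$ is not periodic and has a positive exponent, then it also has a negative one. Katok's theorem and the connecting lemma give the claim.

If $\nu$ is not periodic and has no positive exponent, apply Theorem C. Take $\Delta\subset V$, with closure disjoint from $q_Y$ when $S(Y)=W^u(q_Y)$. The connecting lemma gives $Y'\in\mathcal V$ and an orbit from $S(Y')$ to $W$. We can start it at a point whose backward orbit avoids $\Delta$. Theorem C then contradicts \eqref{nosink}. The claim is proved.

Shrinking $V$ and $\delta$, we get saddles $O_k$ of smooth flows $Y_k\to X$ that converge to a subset of $A$. By Lemma \ref{per} and \eqref{nosink}, a subsequence has bounded periods or is uniformly dominated. So Lemma \ref{lim} applies and gives a saddle $p\subset A$.

Since $W^u(p)\subset A$, property (G6) gives a neighborhood $\cU'$ of $X$ in which $W^u(p_Y)$ meets no basin of a sink. Take $T$ from Lemma \ref{per} for $\cU'$, larger than the period of $p$, and take $O$ from Lemma \ref{lim}. The properties of $O$ and the transverse intersection of $W^u(p)$ with $W^s(O)$ persist for smooth flows near $X$. Lemma \ref{per} now gives a flow in $\cU'$ for which $W^u(p)$ meets the basin of a sink. This is a contradiction.
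\end{proof}

\begin{proof}[Proof of Theorem B and Corollary \ref{sing}]
Let $A$ be a quasi-attractor that contains a critical orbit and is not a sink. By Proposition \ref{main} it is LPF-dominated. If it is nonsingular, it is hyperbolic by (G4), and so it is a hyperbolic attractor. Otherwise it is a singular-hyperbolic attractor for $X$ or $-X$. A quasi-attractor of $X$ that is an attractor of $-X$ is open, hence equal to $M$, and (G5) excludes this. This proves Theorem B. The corollary follows from (G3), applying Theorem B to $X$ or $-X$.
\end{proof}

\section{Proof of Theorem A}

\noindent
We need one more lemma for the statements about measure.

\begin{lemma}\label{last}
Let $X$ be $C^1$ generic and let $C$ be a chain class disjoint from $\cl(\sink(X))$. Suppose that periodic orbits $O_k$ of flows $Y_k\to X$ converge to a subset of $C$, with $\limsup\di(O_k)\le0$. Then $C$ is LPF-dominated.
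\end{lemma}

\begin{proof}
The map $Y\mapsto\cl(\sink(Y))$ is lower semicontinuous, hence continuous at generic flows. So there is a neighborhood of $C$ that meets no sink of any flow near $X$. After small perturbations, the $Y_k$ are smooth and the $O_k$ are hyperbolic with negative divergence. They are therefore saddles.

By Lemma \ref{per}, a subsequence has bounded periods or is uniformly dominated. If $C$ were not LPF-dominated, Lemma \ref{lim} would give saddles in $C$ which Lemma \ref{per} turns into sinks near $C$. This is impossible.
\end{proof}

\begin{proof}[Proof of Theorem A]
(1) Basins of attractors are open. Let $U$ be a ball of the basis. By (G2) it contains a point whose omega-limit set is a quasi-attractor $A$. If $A$ contains a critical orbit, then $U$ meets $\cB(X)$ by Theorem B.

Otherwise $A$ has empty interior by (G2). If $U$ met no basin of a sink, then $A$ would be LPF-dominated by Proposition \ref{main}, and hence hyperbolic. It would then contain a periodic orbit, a contradiction. So $U$ meets $\cB(X)$ in this case too.

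(2) For almost every $x$, the set $\omega(x)$ supports an ergodic measure $\nu$ with $\int\di X\,d\nu\le0$ \cite[\S3]{AMS}. Let $C$ be the chain class containing $\omega(x)$.

Discard the stable manifolds of the singularities that are not sinks, the singular-hyperbolic attractors of $-X$ with singularities, and the basins of the hyperbolic classes that are not attractors. By (G5) this removes a set of measure zero. If $x\notin\cB(X)$ remains, then $C$ is nonsingular by Corollary \ref{sing}. It is also not hyperbolic, and so it is not LPF-dominated.

By the ergodic closing lemma \cite{Ma,W}, $\nu$ and its support are limits of periodic orbits of flows converging to $X$. Lemma \ref{last} shows that $C$ meets $\cl(\sink(X))$. As $C$ is not a sink, it is accumulated by infinitely many sinks.

(3) The statement on measure follows from (2). Only finitely many attractors contain singularities. Suppose that there are infinitely many nontrivial hyperbolic attractors $A_k$. By the volume argument in Proposition \ref{main}, each $A_k$ carries a measure with nonpositive mean divergence, and hence a saddle $O_k$ with $\di(O_k)<1/k$.

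A subsequence of the $O_k$ converges to a subset of a class $C$, which is not one of the finitely many sinks. By Lemma \ref{last} and (G4), $C$ is hyperbolic or is a singular-hyperbolic attractor for $X$ or $-X$. In either case it is isolated in the chain recurrent set, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surf}]
Fix an open set $U$ of the surface. The diffeomorphisms with a hyperbolic attractor whose basin meets $U$ form an open set. To see that this set is dense, suspend a smooth diffeomorphism and apply Theorem A(1) to a nearby generic flow. That flow is nonsingular, and its return map is $C^1$ close to the given diffeomorphism. Finally, let $U$ run over a countable basis.
\end{proof}

\end{document}
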